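\documentclass[10pt,conference,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}
\newtheorem{defn}{Definition}

\begin{document}
\title{A sharp reverse Minkowski theorem\\ for the flatness factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The secrecy of a lattice wiretap code is governed by its flatness factor, that is, by the theta series of the dual lattice. Regev and Stephens-Davidowitz asked whether $\Z^n$ maximizes $\sum_{x\in L}e^{-\pi t|x|^2}$ among all stable lattices $L$, and proved that it does for $t\ge (n+2)/2\pi$. We prove this in every dimension as soon as $t$ or $1/t$ exceeds an absolute constant. Consequently, when $n$ is large, $\Z^n$ is the exact worst case for the flatness factor and the smoothing parameter throughout the range used for secrecy. We also show that, at all noise variances above an absolute constant, $\Z^n$ maximizes the capacity of the mod-lattice channel among stable lattices.
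\end{abstract}

\section{Introduction}
A lattice code for Wyner's wiretap channel \cite{Wyner} hides a message in a coset of a lattice. Ling, Luzzi, Belfiore and Stehl\'e \cite{LLBS} showed that the code is semantically secure if the eavesdropper's noise is close enough to uniform modulo that lattice. The deviation from uniformity, called the \emph{flatness factor}, equals $\Theta_L(t)-1$. Here $L$ is the dual lattice, $t$ is proportional to the noise variance, and
\[
\Theta_L(t)=\sum_{x\in L}e^{-\pi t\abs{x}^2}.
\]

Under fading, the transmitter does not know which deformation of the lattice the eavesdropper will see, so one needs bounds on $\Theta_L$ that hold for a whole class of lattices. Luzzi, Ling and Vehkalahti \cite{LLV} use a bound in terms of the minimum distance of $L$, and control that distance through class field towers. For a general lattice, however, the minimum distance can misjudge the required noise variance by a factor of order $n$. One would like to know which geometric quantity controls the flatness factor, and how large the flatness factor can be when this quantity is given.

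Dadush conjectured that the relevant quantities are the determinants of the sublattices of $L$ (see \cite{DR}). This is the \emph{reverse Minkowski theorem} of Regev and Stephens-Davidowitz \cite{RS24}: if all sublattices have determinant at least $1$, then $\Theta_L(t)\le 3/2$ for $t=100(\ln n+2)^2$. They asked for the optimal value of $t$, and more precisely whether
\begin{equation}\label{conj}
\Theta_L(t)\le\Theta_{\Z^n}(t)
\end{equation}
for all such lattices. The essential case is that of \emph{stable} lattices, which in addition have determinant $1$.

Inequality (\ref{conj}) was proved in \cite{RS24} when $t$ or $1/t$ is at least $(n+2)/2\pi$. For large $t$ this covers only flatness factors that are exponentially small in $n$. The proof shows that there are no local maxima in that range, as does the proof of an analogous result for the Epstein zeta function \cite{ERS}. In general, local maxima do exist \cite{HMTVZ}. For unimodular lattices, (\ref{conj}) says that the secrecy function studied by Belfiore and Sol\'e \cite{BS} is at least $1$. This is known up to rank $32$ and for several special families \cite{BL,Kom1,Kom2,SDS}. Recently, Letwin, Reis and Rothvoss \cite{LRR} characterized the determinant condition, up to a universal dilation, through strongly log-concave measures. Such a dilation changes the exponent in the decay of $\ln\Theta_L(t)$, so it does not yield (\ref{conj}).

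In this paper we prove (\ref{conj}) for all stable lattices whenever $t\ge t_0$ or $t\le1/t_0$, where $t_0$ does not depend on the dimension. Equality holds only for $\Z^n$. Since the flatness factor of $\Z^n$ becomes small at $t\approx(\ln n)/\pi$, this gives the exact optimal parameter in the reverse Minkowski theorem for all large $n$. It also gives the sharp exponent for the number of short lattice vectors. The same argument shows that $\Z^n$ maximizes the relative entropy between the reduced noise and the uniform distribution.

We follow the variational strategy of \cite{SW,RS24}, but we optimize over the lattice and over $t$ together. A counterexample then yields a local maximum at which $\ln\Theta_L$ has a bounded logarithmic derivative in $t$. From such a local maximum we construct a periodic vector field that is almost linear on a wide Gaussian. This field estimates the noise from its reduction modulo the lattice, at a noise level where stability forbids it. The use of periodic functions as decoders goes back to Aharonov and Regev \cite{AR}.

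The interval $1/t_0<t<t_0$, which contains the point $t=1$ of the Belfiore--Sol\'e problem, remains open. Our constant $t_0$ is effective but very large.

\section{Preliminaries}
We write $\abs{\cdot}$ for the Euclidean norm of vectors, matrices and tensors, and $\preceq$ for the order on symmetric matrices. For a symmetric matrix $B$ we put $\partial_B=\sum_{i,l}B_{il}\partial_i\partial_l$.

\subsection{Flatness factor and Gaussian measures on the torus}
Let $L\subset\R^n$ be a lattice of rank $n$ with dual $L^*$, and put $F_L(t)=\ln\Theta_L(t)$. With the conventions of \cite{LLV}, the flatness factor of a lattice $\Lambda\subset\C^k=\R^{2k}$ is
\begin{equation}\label{flat}
\epsilon_\Lambda(\sigma)=\Theta_{\Lambda^*}(\pi\sigma^2)-1 .
\end{equation}

We work on the torus $\T_L=\R^n/\sqrt{2\pi}L^*$. Integrals, densities and norms $\norm{\cdot}_q$ on $\T_L$ refer to the uniform probability measure. Let $p_\Sigma$ be the density of the image of $\Nor(0,\Sigma)$ in $\T_L$, and let $p_t=p_{tI}$. Then
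\begin{equation}\label{fourier}
p_t(z)=\sum_{x\in L}e^{-\pi t\abs{x}^2}e^{i\sqrt{2\pi}\langle x,z\rangle},\qquad
\max p_t=p_t(0)=\norm{p_{t/2}}_2^2=\Theta_L(t).
\end{equation}
Draw $x\in L$ with probability $e^{-\pi t\abs{x}^2}/\Theta_L(t)$, and set $X=\sqrt{2\pi}\,x$ and $M_L(t)=\E XX^T$. Thus $\tr M_L(t)=-2F_L'(t)$. The Poisson formula and its derivative under linear deformations of $L$ read
\begin{equation}\label{poisson}
\Theta_L(t)=\frac{\Theta_{L^*}(1/t)}{t^{n/2}\det L},\qquad tM_L(t)+t^{-1}M_{L^*}(1/t)=I .
\end{equation}
Regev and Stephens-Davidowitz \cite{RS17} proved that $f=p_t/p_t(0)$ satisfies $f(z+w)f(z-w)\ge f(z)^2f(w)^2$ for all $z,w$. Expanding at $w=0$ and using (\ref{poisson}), we get
\begin{equation}\label{semiconvex}
\nabla^2\ln p_t(z)\succeq-M_L(t)\succeq-I/t\qquad\text{for all }z.
\end{equation}

For a smooth positive probability density $\nu$ on $\T_L$, the relative entropy and the Fisher information matrix are
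\[
D(\nu)=\int\nu\ln\nu\ge0,\qquad J(\nu)=\int\frac{\nabla\nu\,\nabla\nu^T}{\nu}.
\]
We will use two standard facts: $J(\nu*\mu)\preceq J(\nu)$ for every probability measure $\mu$, and de Bruijn's identity
\begin{equation}\label{bruijn}
\frac{d}{ds}D(\nu*p_{s\Sigma})=-\frac12\tr\big(\Sigma J(\nu*p_{s\Sigma})\big).
\end{equation}
The quantity $D_L(t)=D(p_t)$ is the capacity of the additive Gaussian channel on $\T_L$ \cite{FTC}. It bounds the leakage to an eavesdropper who observes that channel. By (\ref{fourier}), $D_L(t)\le F_L(t)$.

\subsection{Stable lattices}
Sublattices may have any rank, and each lattice is viewed inside its own span.
\begin{defn}
Let $\delta(L)$ be the minimum of $(\det W)^{1/\rk W}$ over the nonzero sublattices $W\subseteq L$. The lattice $L$ is \emph{weakly stable} if $\delta(L)\ge1$, and \emph{stable} if moreover $\det L=1$. A stable lattice is \emph{strictly stable} if it has no nonzero proper sublattice of determinant $1$.
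\end{defn}

For a primitive sublattice $W$, we denote by $L/W$ the orthogonal projection of $L$ to $W^\perp$. The following facts are standard \cite{Grayson,RS24}.
\begin{itemize}
\item A lattice has finitely many sublattices of determinant below any given bound.
\item The stable lattices of rank $n$ form a compact set, closed under duality. The strictly stable ones are interior points of this set among lattices of determinant $1$.
\item If $L$ is weakly stable and $\det W=1$, then $W$ is primitive and stable, and $L/W$ is weakly stable with the same determinant as $L$.
\item Every lattice has a \emph{canonical filtration} $0=L_0\subset\dots\subset L_r=L$ by primitive sublattices, in which $L_i/L_{i-1}$ is $d_i$ times a stable lattice and $\delta(L)=d_1<\dots<d_r$.
\end{itemize}

\begin{lem}\label{split}
If $W\subseteq L$ is primitive, then $F_L(t)\le F_W(t)+F_{L/W}(t)$, with equality only if $L$ is the orthogonal sum of $W$ and $L/W$. Likewise $D_L(t)\le D_W(t)+D_{L/W}(t)$.
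\end{lem}
\begin{IEEEproof}
By the Poisson formula, a translate of $W$ inside its span has Gaussian mass at most $\Theta_W(t)$, with equality only for $W$ itself. Summing over the cosets of $W$ in $L$ gives the first claim.

Projection to the span of $W$ induces a surjection $\T_L\to\T_W$ with kernel $\T_{L/W}$. The components of a Gaussian vector along $W$ and $W^\perp$ are independent. Hence its conditional law on each fibre is a mixture of translates of the Gaussian law on $\T_{L/W}$. The second claim follows from the chain rule and the convexity of relative entropy.
\end{IEEEproof}

\subsection{Log-concave lifts}
We need a logarithmic Sobolev inequality on $\T_L$ whose constant does not depend on $n$. It comes from strongly log-concave lifts, which were constructed under weak stability by Letwin, Reis and Rothvoss \cite{LRR}. We claim no novelty for the results of this subsection, and give short proofs of the versions that we use.

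\begin{defn}
A \emph{$C$-lift} for $L$ is a smooth even probability density $e^{-V}$ on the span of $L$ such that $\nabla^2V\succeq I/C$ and whose image in $\T_L$ is uniform. The last condition means that its characteristic function vanishes on $\sqrt{2\pi}L\setminus\{0\}$.
\end{defn}

\begin{lem}\label{lift}
If $M_L(1)\preceq I/2$, then $L$ has a $2$-lift. If $L$ has a $C$-lift, then for all $t>0$ and all smooth positive densities $\nu$,
\begin{equation}\label{lsi}
F_L(t)\le\frac C2\tr M_L(t),\qquad D(\nu)\le\frac C2\tr J(\nu),\qquad \norm{p_{t+2C}}_4\le\norm{p_t}_2 .
\end{equation}
\end{lem}
\begin{IEEEproof}
Divide the density of $\Nor(0,I)$ on $\R^n$ by $p_1$. The resulting probability density has uniform image in $\T_L$. By (\ref{semiconvex}), its potential has Hessian $I+\nabla^2\ln p_1\succeq I-M_L(1)$. This proves the first claim.

Now let $U$ be distributed according to a $C$-lift. By the Bakry--\'Emery criterion \cite{BGL}, its law satisfies $\mathrm{Ent}(f^2)\le2C\,\E\abs{\nabla f}^2$, and in particular $\E UU^T\preceq CI$. Taking $f=\sqrt\nu$ gives the second inequality in (\ref{lsi}). By Gross's theorem \cite{BGL}, that inequality implies $\norm{h*p_s}_q\le\norm{h}_2$ whenever $e^{s/C}\ge q-1$, which gives the third. Finally, (\ref{semiconvex}) and evenness give $\ln p_t(z)\ge F_L(t)-z^TM_L(t)z/2$. Therefore
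\[
0\ge\int\ln p_t=\E\ln p_t(U)\ge F_L(t)-\frac C2\tr M_L(t),
\]
which is the first inequality.
\end{IEEEproof}

\begin{lem}\label{half}
If $L$ is stable of rank $n$, then $F_L(1)\le n/2$.
\end{lem}
\begin{IEEEproof}
We argue by induction on $n$, and may assume that $L$ maximizes $F_L(1)$ among stable lattices. If $L$ is not strictly stable, apply Lemma \ref{split}. Otherwise $L$ is a critical point among lattices of determinant $1$, so $M_L(1)$ is scalar. By (\ref{poisson}), $F_L(1)=F_{L^*}(1)$, and one of $M_L(1)$, $M_{L^*}(1)$ is at most $I/2$. Apply Lemma \ref{lift} to that lattice.
\end{IEEEproof}

\begin{lem}\label{exist}
Every weakly stable lattice has a $C_0$-lift, where $C_0=2e^6$.
\end{lem}
\begin{IEEEproof}
We argue by induction on the rank $n$. Consider the pairs $(W,A)$ such that $W\subseteq L$ is primitive (possibly $0$ or $L$), $A$ is an invertible linear map of $W^\perp$ with operator norm at most $e^3$, and $L'=A(L/W)$ is weakly stable. Give such a pair the score
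\[
F_{L'}(1)+\tfrac12\ln\det L'-\rk L',
\]
which is $0$ for $W=L$. Since $\det L'\ge1$, only finitely many $W$ occur, and for each of them $A$ ranges over a compact set. Choose a pair with maximal score. The pair $(0,e^3I)$ has positive score, so $L'\ne0$.

Suppose that $L'$ has a sublattice $W'$ of rank $r\ge1$ and determinant $1$. Up to isometry, $L'/W'$ also comes from an admissible pair, because the map induced by $A$ on the quotients has norm at most $e^3$. By Lemmas \ref{split} and \ref{half}, its score is larger by at least $r/2$, a contradiction.

Hence $e^{-\varepsilon B}L'$ is still weakly stable for $B\succeq0$ and small $\varepsilon>0$, and comes from an admissible pair. The derivative of its score at $\varepsilon=0$ is $\tr(BM_{L'}(1))-\frac12\tr B$, and must be nonpositive. So $M_{L'}(1)\preceq I/2$, and $L'$ has a $2$-lift. The image of this lift under $A^T$ is a $C_0$-lift for $L/W$.

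The lattice $W$ is weakly stable and has smaller rank, so it has a $C_0$-lift too. Take the product of the two lifts. Its characteristic function vanishes at $\sqrt{2\pi}x$ for $x\in L\setminus W$ because of the factor for $L/W$, and for $x\in W\setminus\{0\}$ because of the factor for $W$.
\end{IEEEproof}

For a stable lattice, (\ref{lsi}) now gives $F_L\le-C_0F_L'$. Together with Lemma \ref{half}, this yields
\begin{equation}\label{apriori}
D_L(t)\le F_L(t)\le\frac n2\,e^{-(t-1)/C_0}\qquad(t\ge1).
\end{equation}

\section{Extremality of the cubic lattice}
Our main result is the following.

\begin{theorem}\label{main}
There is an absolute constant $t_0\ge1$ such that, for every $n\ge1$ and every stable lattice $L\subset\R^n$:
\begin{enumerate}
\item[(a)] if $t\ge t_0$ or $0<t\le1/t_0$, then $\Theta_L(t)\le\Theta_\Z(t)^n$, with equality only if $L$ is isometric to $\Z^n$;
\item[(b)] if $t\ge t_0$, then $D_L(t)\le nD_\Z(t)$.
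\end{enumerate}
\end{theorem}

The proof occupies the next three subsections. We first show that a certain kind of heat flow cannot exist on the torus of a stable lattice. We then study the densities attached to a local maximum, and show that a counterexample would produce such a flow.

\subsection{An obstruction for heat flows}
By a \emph{heat flow} we mean a family $(\nu_s)_{s\ge-s_*}$ of smooth, positive, even probability densities on $\T_L$ such that $\nu_{s+u}=\nu_s*p_u$ for $u>0$.

\begin{prop}\label{core}
For every $K\ge1$ there are $s_*,\eta>0$ with the following property. If $L$ is stable of rank $n\ge2$ and $j>0$, then no heat flow $(\nu_s)_{s\ge-s_*}$ on $\T_L$ satisfies all of
\begin{enumerate}
\item[(i)] $J(\nu_0)\preceq jI$ and $D(\nu_0)\ge nj/K$;
\item[(ii)] $D(\nu_{-s})\le Ke^{Ks}nj$ for $0\le s\le s_*$;
\item[(iii)] $\int(\partial_B\nu_0)^2/\nu_0\le\eta j\abs{B}^2$ for all symmetric $B$ with $\tr B=0$.
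\end{enumerate}
\end{prop}

Condition (iii) controls only the traceless part of second derivatives. The next lemma shows that this is enough for odd functions. It is the only place where $n\ge2$ is used.

\begin{lem}\label{tensor}
Let $T$ be a symmetric tensor of odd order $\ell\ge3$ on $\R^n$, $n\ge2$. Let $T^\circ$ be its traceless part with respect to the first two indices. Then $\abs{T^\circ}^2\ge\abs{T}^2/3$.
\end{lem}
\begin{IEEEproof}
We have $\abs{T^\circ}^2=\abs{T}^2-\abs{\tr T}^2/n$. Put $f(x)=T(x,\dots,x)$, and use the inner product $\langle f,g\rangle=(f(\partial)g)(0)$ on polynomials. Then
\[
\langle f,f\rangle=\ell!\abs{T}^2,\qquad\langle f,\abs{x}^2\Delta f\rangle=\langle\Delta f,\Delta f\rangle=\ell!\,\ell(\ell-1)\abs{\tr T}^2 .
\]
The forms $\abs{x}^{2i}h$, with $h$ harmonic of degree $\ell-2i$, span the forms of degree $\ell$. On them the self-adjoint operator $\abs{x}^2\Delta$ has eigenvalue $2i(n+2\ell-2i-2)$. Since $2i\le\ell-1$, this is at most $(\ell-1)(n+\ell-1)$. Hence $\abs{\tr T}^2\le(n+\ell-1)\abs{T}^2/\ell$, and so $\abs{T^\circ}^2\ge(1-1/n)(1-1/\ell)\abs{T}^2\ge\abs{T}^2/3$.
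\end{IEEEproof}

\begin{IEEEproof}[Proof of Proposition \ref{core}]
We begin by fixing constants that depend only on $K$. Put $s_0=1/K$ and $\beta=1/(KC_0)$. Choose $s_1\ge2$ so that $\tau=s_0+s_1$ satisfies
\begin{equation}\label{choice1}
\tfrac12e^{-(\tau/2-1)/C_0}\le\beta^2/100 .
\end{equation}
Put $C_1=Ke^{2Ks_1}$, and choose a positive integer $N$ such that
\begin{equation}\label{choice2}
\frac{C_1}{N}\le\frac\beta2,\qquad\frac{C_1}{2N}\ln\frac{\tau}{s_0}\le\frac{\beta^2}{100}.
\end{equation}
Finally let $s_*=2s_1$ and $\eta=(s_0/\tau)^N$. Suppose that a heat flow satisfies (i)--(iii).

\emph{Step 1: a periodic field that is almost linear at variance $s_0$.}
By (i) and (\ref{bruijn}), $D(\nu_{s_0})\ge nj/K-s_0nj/2=nj/(2K)$. By Lemma \ref{exist} and (\ref{lsi}), the matrix $J_0=J(\nu_{s_0})$ therefore satisfies
\begin{equation}\label{J0}
J_0\preceq jI,\qquad\tr J_0\ge\beta nj .
\end{equation}
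Define smooth, odd, periodic vector fields by
\[
v=-\nabla\ln\nu_{s_0},\qquad G_0(z)=\int v(w+z)\,\nu_0(w)\,dw .
\]
Let $Z_0\sim\Nor(0,s_0I)$ and $T_\ell=\E\nabla^\ell G_0(Z_0)$. Then $T_\ell=0$ for even $\ell$, and $T_1=\int(\nabla v)\nu_{s_0}=J_0$.

Let $B_a(z)$ be the traceless part of the Hessian of the $a$-th component of $G_0$. Fix $z$ and put $B=B_a(z)$. Integrating by parts twice and using (iii), we find
\[
\abs{B}^2=\int v_a(w+z)\,\partial_B\nu_0(w)\,dw\le\Big(\int v_a(w+z)^2\nu_0(w)\,dw\Big)^{1/2}(\eta j)^{1/2}\abs{B}.
\]
It follows that $\sum_a\E\abs{B_a(Z_0)}^2\le\eta j\tr J_0\le\eta nj^2$. By the Hermite expansion and Lemma \ref{tensor}, applied to each component, the left side is at least $\frac13\sum_{\ell\ge3}s_0^{\ell-2}\abs{T_\ell}^2/(\ell-2)!$. Since $s_0\le1$,
\begin{equation}\label{nonlinear}
\sum_{\ell\ge3}\frac{s_0^\ell}{\ell!}\abs{T_\ell}^2\le\eta nj^2 .
\end{equation}

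\emph{Step 2: passing to a large variance.}
Let $J_1=J(\nu_{-s_1})$. By (\ref{bruijn}), the monotonicity of $J$ and (ii),
\[
\tr J_1\le\frac{2}{s_1}D(\nu_{-2s_1})\le C_1nj .
\]
Let $\Pi$ be the orthogonal projection onto the sum of the eigenspaces of $J_1$ with eigenvalue at most $Nj$. Its kernel has dimension $q\le C_1n/N$. Put
\[
\Sigma=s_0I+s_1\Pi,\qquad\nu'=\nu_{-s_1}*\Nor\big(0,s_1(I-\Pi)\big),\qquad G(z)=\int v(w+z)\,\nu'(w)\,dw,
\]
and let $Z\sim\Nor(0,\Sigma)$. We claim that
\begin{equation}\label{normG}
\E\abs{G(Z)}^2\le3\tau nj^2 .
\end{equation}

Since $\nu'*p_\Sigma=\nu_{s_0}=\nu_0*p_{s_0}$, we have $\E\nabla^\ell G(Z)=T_\ell$ for every $\ell$. Use orthonormal coordinates in which $\Pi$ is diagonal. For a multi-index $\alpha$, let $\abs{\alpha}$ be its total degree and $d(\alpha)$ its degree in the coordinates of the range of $\Pi$. Put
\[
w_\alpha=\frac{s_0^{\abs{\alpha}}}{\alpha!}\abs{\E\,\partial^\alpha G(Z)}^2,\qquad\widetilde w_\alpha=(\tau/s_0)^{d(\alpha)}w_\alpha .
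\]
The Hermite expansion with respect to $Z$ gives
\[
\E\abs{G(Z)}^2=\sum_\alpha\widetilde w_\alpha,\qquad\tau\sum_a\E\abs{\Pi\nabla G_a(Z)}^2=\sum_\alpha d(\alpha)\widetilde w_\alpha .
\]
We divide the nonzero terms of the first sum into three groups.

The terms with $\abs{\alpha}=1$ contribute $\tr(J_0\Sigma J_0)\le\tau nj^2$.

By (\ref{nonlinear}), $\sum_{\abs{\alpha}\ge3}w_\alpha\le\eta nj^2$. So the terms with $\abs{\alpha}\ge3$ and $d(\alpha)\le N$ contribute at most $(\tau/s_0)^N\eta nj^2=nj^2\le\tau nj^2$.

For the terms with $d(\alpha)>N$, note that $\nabla G_a(z)=-\int v_a(w+z)\nabla\nu'(w)\,dw$ and $\Pi J(\nu')\Pi\preceq\Pi J_1\Pi\preceq NjI$. The Cauchy--Schwarz inequality gives
\[
\abs{\Pi\nabla G_a(z)}^2\le Nj\int v_a(w+z)^2\nu'(w)\,dw .
\]
Averaging over $Z$ and summing over $a$, we obtain $\sum_\alpha d(\alpha)\widetilde w_\alpha\le\tau Nj\tr J_0\le\tau Nnj^2$. So these terms also contribute at most $\tau nj^2$, and (\ref{normG}) follows.

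\emph{Step 3: contradiction with stability.}
By (\ref{J0}) and (\ref{choice2}), $\tr(\Pi J_0)\ge\beta nj-qj\ge\beta nj/2$. Because $G$ is periodic, we may integrate by parts on the torus:
\[
\tr(\Pi J_0)=\int\dv(\Pi G)\,p_\Sigma=-\int\langle G,\Pi\nabla p_\Sigma\rangle\le\big(\E\abs{G(Z)}^2\big)^{1/2}\big(\tr(\Pi J(p_\Sigma))\big)^{1/2}.
\]
Using (\ref{normG}) and $\Sigma\succeq\tau\Pi$, we get $\tr(\Sigma J(p_\Sigma))\ge\beta^2n/12$. By (\ref{bruijn}) and the monotonicity of $J$,
\[
D(p_{\Sigma/2})\ge\tfrac14\tr(\Sigma J(p_\Sigma))\ge\beta^2n/48 .
\]
On the other hand, the density of $\Nor(0,\Sigma/2)$ is at most $(\tau/s_0)^{q/2}$ times that of $\Nor(0,\tau I/2)$. Hence (\ref{fourier}), (\ref{apriori}), (\ref{choice1}) and (\ref{choice2}) give
\[
D(p_{\Sigma/2})\le\ln\max p_{\Sigma/2}\le F_L(\tau/2)+\frac q2\ln\frac\tau{s_0}\le\beta^2n/50 ,
\]
a contradiction.
\end{IEEEproof}

\subsection{Local maxima}
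In this subsection, local maxima are taken over lattices of determinant $1$, with $t$ fixed. We show that they satisfy condition (iii) with $\eta$ of order $1/t$.

\begin{lem}\label{local}
Let $B$ be any symmetric matrix with $\tr B=0$.
\begin{enumerate}
\item[(a)] Suppose that $L$ is a local maximum of $F_L(t)$. Put $m=-2F_L'(t)/n$ and $\nu=p_{t/2}^2/\Theta_L(t)$. Then
\[
J(\nu)=4mI,\qquad D(\nu)\ge F_L(t),\qquad\int\frac{(\partial_B\nu)^2}{\nu}\le\frac{40m}{t}\abs{B}^2 .
\]
\item[(b)] Suppose that $L$ is a local maximum of $D_L(t)$. Put $m=-2D_L'(t)/n$. Then
\[
J(p_t)=mI,\qquad\int\frac{(\partial_Bp_t)^2}{p_t}\le\frac{2m}{t}\abs{B}^2 .
\]
\end{enumerate}
\end{lem}
\begin{IEEEproof}
We differentiate at $\varepsilon=0$ along $e^{\varepsilon B/2}L$. This amounts to keeping $L$ and replacing the covariance $tI$ by $te^{\varepsilon B}$.

(a) The first derivative of $F$ is $-\frac t2\tr(BM_L(t))$. It vanishes for all traceless $B$, so $M_L(t)=mI$. The second derivative is $\frac{t^2}4\E(X^TBX)^2-\frac t2m\abs{B}^2$, so
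\begin{equation}\label{hess}
\E(X^TBX)^2\le2m\abs{B}^2/t .
\end{equation}
Write $p=p_{t/2}$ and $\xi=\nabla\ln p$. By Parseval's identity, $\int\xi\xi^T\nu=M_L(t)$, and thus $J(\nu)=4mI$. By Jensen's inequality, $D(\nu)\ge-2\ln\int\sqrt\nu=F_L(t)$.

Put $b=\xi^TB\xi$ and $y=\partial_B\nu/(2\nu)$. Then $y\nu=\dv(\nu B\xi)$ and $y-b=\partial_Bp/p$. Parseval's identity gives $\int(y-b)^2\nu=\E(X^TBX)^2$. Integration by parts and (\ref{semiconvex}) give
\[
\int yb\,\nu=-2\int(B\xi)^T(\nabla^2\ln p)(B\xi)\,\nu\le\frac4t\int\abs{B\xi}^2\nu=\frac{4m}{t}\abs{B}^2 .
\]
Since $y^2\le(y-b)^2+2yb$, we conclude from (\ref{hess}) that $\int y^2\nu\le10m\abs{B}^2/t$, as required.

(b) Now write $p=p_t$, $\xi=\nabla\ln p$, $b=\xi^TB\xi$ and $y=\partial_Bp/p$, so that $\partial_B\ln p=y-b$. The first two derivatives of the density are
\[
\dot p=\tfrac t2\partial_Bp,\qquad\ddot p=\tfrac{t^2}4\partial_B\partial_Bp+\tfrac t2\partial_{B^2}p .
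\]
The first derivative of $D$ is $-\frac t2\tr(BJ(p))$, so $J(p)$ is scalar, and it equals $mI$ by (\ref{bruijn}). The second derivative is
\[
\int\Big(\frac{\dot p^2}{p}+\ddot p\ln p\Big)=\frac{t^2}{4}\int(2y^2-yb)\,p-\frac t2m\abs{B}^2\le0 .
\]
As in (a), $\int yb\,p=-2\int(B\xi)^T(\nabla^2\ln p)(B\xi)\,p\le2m\abs{B}^2/t$. Hence $\int y^2p\le2m\abs{B}^2/t$.
\end{IEEEproof}

To check condition (ii) in case (a), we must run the heat flow backwards from $\nu$.

\begin{lem}\label{back}
Let $L$ be stable and $t>4s_*+4C_0$. There is a heat flow $(\nu_s)_{s\ge-s_*}$ such that $\nu_0=p_{t/2}^2/\Theta_L(t)$ and
\[
D(\nu_{-s})\le2F_L(t-4s-4C_0)\qquad(0\le s\le s_*).
\]
\end{lem}
\begin{IEEEproof}
Let $U,U'\sim\Nor(0,sI)$ be independent, and define the smooth, positive, even function
\[
\nu_{-s}(w)=\Theta_L(t)^{-1}\,\E\big[p_{t/2-2s}(w+U)\,p_{t/2-2s}(w-U)\big].
\]
The vectors $U'+U$ and $U'-U$ are independent with law $\Nor(0,2sI)$. Therefore $\E\nu_{-s}(w+U')=\nu_0(w)$. It follows that $\nu_{-s}$ is a probability density. Since convolution with a Gaussian is injective, these densities and the densities $\nu_s=\nu_0*p_s$, $s>0$, form a heat flow.

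By H\"older's inequality, $\Theta_L(t)\ge1$ and (\ref{lsi}),
\[
\norm{\nu_{-s}}_2\le\norm{p_{t/2-2s}}_4^2\le\norm{p_{t/2-2s-2C_0}}_2^2=\Theta_L(t-4s-4C_0).
\]
We conclude with Jensen's inequality $D(\nu_{-s})\le\ln\norm{\nu_{-s}}_2^2$.
\end{IEEEproof}

\subsection{Proof of Theorem \ref{main}}
We treat both parts together. Let $Q_L$ stand for $F_L$ or for $D_L$, and put $c(t)=Q_\Z(t)$. By (\ref{fourier}), $c$ is an analytic function of $e^{-\pi t}$ near $0$, with leading term $2e^{-\pi t}$ or $e^{-2\pi t}$ respectively.

Take $s_*$ and $\eta$ from Proposition \ref{core} with $K=C_0e^{60C_0}$. Fix an absolute constant $t_1$ such that
\[
t_1\ge10/\eta,\qquad t_1\ge8s_*+8C_0,
\]
and such that $3\le-c'(t)/c(t)\le7$ and $c(t)\ge e^{-7t}$ for all $t\ge t_1/2$, in both cases. Put $t_0=2t_1$.

Let $\chi(u)$ be $0$ for $u\le0$, $4u^2$ for $0\le u\le1$, and $8u-4$ for $u\ge1$. We use the comparison function
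\[
g(t)=c(t)\,e^{\chi(t_0-t)}\qquad(t\ge t_1/2).
\]
It is continuously differentiable, equals $c$ on $[t_0,\infty)$, and satisfies
\begin{equation}\label{g}
3\le-g'/g\le15,\qquad g(t)\ge e^{t_1-4}>1/2\quad\text{for }t\le t_1 .
\end{equation}
For stable $L$ of rank $n$ and $t\ge t_1/2$, put $\Phi(L,t)=Q_L(t)-ng(t)$.

\medskip
\emph{Claim. If $n\ge2$ and $\Phi$ attains a nonnegative maximum at $(L,t)$, then $L$ is not strictly stable.}
\medskip

Suppose that $L$ is strictly stable. Then it is a local maximum of $Q_L(t)$ among lattices of determinant $1$. By (\ref{apriori}) and (\ref{g}) we have $t>t_1$, so $Q_L'(t)=ng'(t)$. Thus $m=-2Q_L'(t)/n$ lies between $6g(t)$ and $30g(t)$. From $\Phi(L,t)\ge0$ and (\ref{lsi}),
\begin{equation}\label{tangent}
nm/30\le Q_L(t)\le C_0nm/2 .
\end{equation}
For $0\le u\le t/2$, maximality gives $\Phi(L,t-u)\le\Phi(L,t)$, and hence
\begin{equation}\label{heated}
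Q_L(t-u)\le Q_L(t)+ng(t)e^{15u}\le C_0e^{15u}nm .
\end{equation}

If $Q=F$, take the heat flow of Lemma \ref{back} and $j=4m$. Conditions (i) and (iii) of Proposition \ref{core} follow from Lemma \ref{local}(a), (\ref{tangent}) and $10/t\le\eta$. Condition (ii) holds because (\ref{heated}) gives $D(\nu_{-s})\le2C_0e^{60s+60C_0}nm$.

If $Q=D$, take $\nu_s=p_{t+s}$ and $j=m$. The three conditions follow directly from Lemma \ref{local}(b), (\ref{tangent}) and (\ref{heated}).

In both cases Proposition \ref{core} is contradicted, which proves the claim.

\medskip
We now show by induction on $n$ that $\Phi\le0$. For $n=1$ this is the inequality $c\le g$. Let $n\ge2$, and suppose that $\Phi$ takes a positive value. By (\ref{apriori}) and the compactness of the set of stable lattices, $\Phi$ attains its maximum at some $(L,t)$. By the claim, $L$ has a nonzero proper sublattice $W$ of determinant $1$. Both $W$ and $L/W$ are stable of smaller rank. Lemma \ref{split} and the induction hypothesis give $\Phi(L,t)\le0$, a contradiction. Since $g=c$ on $[t_0,\infty)$, both inequalities of the theorem hold for $t\ge t_0$.

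Suppose that $F_L(t)=nF_\Z(t)$ for some $t\ge t_0$ and $n\ge2$. Then $(L,t)$ maximizes $\Phi$, so the claim again provides $W$. Equality must hold in Lemma \ref{split}, and in the bounds for $W$ and $L/W$. By induction, $L$ is isometric to $\Z^n$.

Finally, the case $t\le1/t_0$ of (a) follows from (\ref{poisson}), because $L^*$ is stable. This completes the proof of Theorem \ref{main}.

\section{General lattices and fading wiretap channels}
Applying Lemma \ref{split} along the canonical filtration, and Theorem \ref{main} to each quotient, removes the assumption of stability.

\begin{cor}\label{general}
Let $L\subset\R^n$ be any lattice, and let its canonical filtration have quotients of ranks $n_i$ and scales $d_i$. If $t\,\delta(L)^2\ge t_0$, then
\[
\Theta_L(t)\le\prod_i\Theta_\Z(td_i^2)^{n_i}\le\Theta_\Z\big(t\,\delta(L)^2\big)^n,\qquad D_L(t)\le\sum_in_iD_\Z(td_i^2).
\]
The bounds in terms of $(n_i,d_i)$ are attained by the orthogonal sum of the lattices $d_i\Z^{n_i}$.
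\end{cor}

\subsection{Smoothing parameter and short vectors}
Let $\eta_\epsilon(L^*)$ be the smoothing parameter of $L^*$, normalized as the least $s$ with $\Theta_L(s^2)\le1+\epsilon$. We will use the elementary bound $\Theta_\Z(t)\le\exp(2e^{-\pi t})$, valid for $t\ge1$.

\begin{cor}\label{count}
Let $L\subset\R^n$ be weakly stable, for instance integral.
\begin{enumerate}
\item[(a)] If $0<\epsilon\le\Theta_\Z(t_0)^n-1$, then $\eta_\epsilon(L^*)\le\eta_\epsilon(\Z^n)$.
\item[(b)] If $t\ge\max\{t_0,\pi^{-1}\ln(5n)\}$, then $\Theta_L(t)\le3/2$.
\item[(c)] If $0<\kappa\le2ne^{-\pi t_0}$, then $L$ has at most $(2en/\kappa)^\kappa$ vectors with $\abs{x}^2\le\kappa$.
\end{enumerate}
\end{cor}
\begin{IEEEproof}
By Corollary \ref{general}, $\Theta_L(t)\le\Theta_\Z(t)^n\le\exp(2ne^{-\pi t})$ for $t\ge t_0$. This gives (a) and (b). The number of vectors in (c) is at most $e^{\pi t\kappa}\Theta_L(t)$, and we choose $t$ so that $e^{-\pi t}=\kappa/2n$.
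\end{IEEEproof}

The range of $\epsilon$ in (a) grows exponentially with $n$. For integer $\kappa$, the lattice $\Z^n$ has at least $2^\kappa\binom n\kappa$ vectors of squared norm $\kappa$, so neither the exponent nor the constant $2e$ in (c) can be lowered. For comparison, the bound of \cite{RSint} for integral lattices is $2\binom{n+2\kappa-2}{2\kappa-1}$, which has degree $2\kappa-1$ in $n$.

\subsection{Secrecy under fading}
Consider the scheme of \cite{LLV} with an arbitrary coarse lattice $\Lambda_e\subset\C^k$. Alice samples her input from the discrete Gaussian of parameter $\sqrt P$ on the coset of $\Lambda_e$ selected by the message. Eve observes it through nonzero fading coefficients $h_1,\dots,h_k$, with Gaussian noise of variance $\sigma_e^2$. Put
\[
A_h=\diag\Big(\big(1/P+\abs{h_i}^2/\sigma_e^2\big)^{1/2}\Big),\qquad\epsilon_h=\epsilon_{A_h\Lambda_e}(1),\qquad\delta_h=\delta\big((A_h\Lambda_e)^*\big).
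\]
By \cite[Lemma 1]{LLV}, if $\epsilon_h\le1/2$, then Eve's output distributions for any two messages are within $8\epsilon_h$ of each other in $L^1$. Corollary \ref{general} and (\ref{flat}) give the best possible bound on $\epsilon_h$ in terms of $\delta_h$.

\begin{cor}
For every lattice $\Lambda_e$ and every fading realization with $\pi\delta_h^2\ge t_0$,
\[
\epsilon_h\le\Theta_\Z(\pi\delta_h^2)^{2k}-1\le\exp\big(4ke^{-\pi^2\delta_h^2}\big)-1 .
\]
The first inequality is an equality when $A_h\Lambda_e$ is a scaled cubic lattice.
\end{cor}

Thus $\epsilon_h\to0$ whenever $\pi^2\delta_h^2-\ln k\to\infty$, and for cubic lattices this condition is also necessary.

\begin{rem}
This criterion complements the one in \cite{LLV}, and does not reduce the gap to capacity obtained there. The minimum distance gives the better bound for lattices whose duals remain good packings under fading. The criterion above needs no packing or algebraic structure. For instance, it applies to any integral dual lattice at a noise variance of order $\ln k$, where the minimum distance bound may require a variance of order $k$.
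\end{rem}

\end{document}
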